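\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{propA}{Proposition A}
\newtheorem*{remark*}{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\one{\mathbf 1}
\def\e{\mathbf e}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\size}{size}

\begin{document}

\title[Time-frequency analysis with H\"ormander kernels]{The bilinear Hilbert transform and the Carleson operator with H\"ormander kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Carleson--Hunt theorem, and the Lacey--Thiele theorem in the optimal range $p\geq 1$, for all convolution kernels on $\R^n$ that have a bounded Fourier transform and satisfy H\"ormander's integral condition. For Dini kernels we obtain the whole Lacey--Thiele range $p>2/3$, which answers a question of Becker and Durcik.
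\end{abstract}

\maketitle

\section{Introduction}

The operators
\begin{equation}\label{E:ops}
\begin{split}
B_K(f_1,f_2)(x)&:=\int_{\R^n}f_1(x-y)f_2(x+y)K(y)\,dy,\\
C_Kf(x)&:=\sup_{N\in\R^n}\Big|\int_{\R^n}f(x-y)e^{2\pi iN\cdot y}K(y)\,dy\Big|
\end{split}
\end{equation}
are the two basic objects of time-frequency analysis. Throughout, $K$ is a tempered distribution with $\widehat K\in L^\infty$ that agrees with a locally integrable function away from the origin. The functions $f,f_1,f_2$ are Schwartz, and the integrals in \eqref{E:ops} denote pairings with $K$.

For $n=1$ and $K=pv\,\frac1y$, the operator $C_K$ is bounded on $L^p$, $1<p<\infty$, by the theorems of Carleson \cite{C66} and Hunt \cite{H68}; other proofs are in \cite{F73,LT00}. Lacey and Thiele \cite{LT97,LT99} showed that $B_K$ maps $L^{p_1}\times L^{p_2}$ to $L^p$ when
\begin{equation}\label{E:holder}
1<p_1,p_2\leq\infty,\qquad \frac1p=\frac1{p_1}+\frac1{p_2}>0
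\end{equation}
and $p>2/3$. Smooth Calder\'on--Zygmund kernels were treated in \cite{S71,GTT04} for $C_K$ and in \cite{GN01,MTT02} for $B_K$. The bounds for $C_K$ extend to H\"older continuous kernels, see \cite{ZK21}.

Much less regularity is needed for the convolution with $K$ itself. There it suffices to assume the Dini condition
\begin{equation}\label{E:dini}
|K(x-y)-K(x)|\leq\frac{\omega(|y|/|x|)}{|x|^n}\quad(|x|\geq2|y|),\qquad \int_0^1\omega(t)\frac{dt}t<\infty,
\end{equation}
with $\omega$ nondecreasing, or just H\"ormander's condition \cite{H60}
\begin{equation}\label{E:horm}
\sup_{y\neq0}\int_{|x|\geq2|y|}|K(x-y)-K(x)|\,dx<\infty.
\end{equation}
Recently, Becker and Durcik \cite{BD26} proved polylogarithmic bounds for a shifted bilinear Hilbert transform on the line. They deduced that $B_K$ is bounded for $p\geq1$ if \eqref{E:dini} is strengthened by a power of the logarithm. For $p<1$ they require more, namely $\alpha>\frac1p-1$ in the case $\omega(t)=t^\alpha$. They asked whether boundedness can fail for $p\geq1$ under \eqref{E:dini}, or for $p<1$ under some Dini or H\"older regularity.

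We show that it cannot fail anywhere in the range $p>2/3$, and that \eqref{E:horm} is already sufficient when $p\geq1$. For $1\leq q\leq\infty$ and $\frac1q+\frac1{q'}=1$, set
\[
[K]_q:=\|\widehat K\|_\infty+\sup_{y\neq0}\sum_{k:\,2^k\geq2|y|}2^{kn/q'}\|K(\cdot-y)-K\|_{L^q(2^k\leq|x|<2^{k+1})}.
\]
This is the constant in the $L^q$-H\"ormander condition of \cite{KW79}. Up to a dimensional factor it increases with $q$. Condition \eqref{E:horm} gives $[K]_1<\infty$, and \eqref{E:dini} gives $[K]_\infty<\infty$.

\begin{theorem}\label{th:1}
Let $1\leq q\leq\infty$ and assume \eqref{E:holder}. If $p\geq1$, or if
\begin{equation}\label{E:range}
\frac23<p<1\qquad\text{and}\qquad\frac1p+\frac1q<2,
\end{equation}
then, with $C=C(n,p_1,p_2,q)$,
\[
\|B_K(f_1,f_2)\|_{L^p(\R^n)}\leq C[K]_q\|f_1\|_{L^{p_1}(\R^n)}\|f_2\|_{L^{p_2}(\R^n)}.
\]
\end{theorem}

The same method applies to the Carleson operator. To our knowledge, the next result is new even under \eqref{E:dini}.

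\begin{theorem}\label{th:2}
Let $1<p<\infty$. Then, with $C=C(n,p)$,
\[
\|C_Kf\|_{L^p(\R^n)}\leq C[K]_1\|f\|_{L^p(\R^n)}.
\]
\end{theorem}

For $q=1$, the range in Theorem~\ref{th:1} cannot be enlarged.

\begin{prop}\label{pr:counter}
If \eqref{E:holder} holds and $p<1$, then there is a kernel $K\in L^1(\R^n)$, so that $[K]_1<\infty$, for which $B_K$ is not bounded from $L^{p_1}\times L^{p_2}$ to $L^p$.
\end{prop}

\begin{remark*}
For $q\geq2$ the second condition in \eqref{E:range} follows from the first. We do not know whether it is needed when $1<q<2$, and we prove no positive result for $p\leq2/3$.
\end{remark*}

Our starting point is the key step of Dosidis and Slav\'ikov\'a \cite[Section 3]{DS24}, which builds on Muscalu's work \cite{M14}. A frequency-localized kernel that is controlled only in $L^1$ is an average of translated bump functions, so it is enough to estimate shifted operators. In \cite{DS24} this costs a power of the logarithm of the shift, and the loss is absorbed by an exponential gain obtained separately. Under \eqref{E:horm} there is no gain, so we must avoid the loss altogether. We translate a whole block of consecutive scales by one vector. If the blocks are disjoint, then such a shift maps each tree of tiles into a bounded number of trees, and the shifted operators are bounded uniformly. H\"ormander's condition, in turn, allows us to write $K$ as an average of kernels with disjoint blocks.

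Section~\ref{S:red} reduces both theorems to the uniform estimate, Proposition~\ref{pr:shift}. That estimate is proved in Section~\ref{S:proof}, and Proposition~\ref{pr:counter} in Section~\ref{S:counter}.

\section{Reductions}\label{S:red}

Constants implicit in $\lesssim$ depend only on $n$ and on the exponents. We fix an integer $m$ that is large in terms of the same data. We write $D_ku=2^{-kn}u(2^{-k}\cdot)$ and $M_sf=(M|f|^s)^{1/s}$, where $M$ is the Hardy--Littlewood maximal operator. The spectrum of a function is the support of its Fourier transform. For a dyadic cube $I$ with center $c_I$ and side length $\ell(I)$, let
\[
\chi_I(x)=\Big(1+\frac{|x-c_I|^2}{\ell(I)^2}\Big)^{-m},\qquad
\av f_{s,I}=\Big(\frac1{|I|}\int|f|^s\chi_I\Big)^{1/s}.
\]
Up to constants, these averages increase with $s$ and do not change when $I$ is replaced by an adjacent cube of the same size. If $I\subset3Q$ and $\ell(I)\leq\ell(Q)$, then
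\begin{equation}\label{E:local}
\chi_I\lesssim\chi_Q,\qquad \av f_{s,I}\lesssim\inf_IM_s(f\one_{5Q})+\av f_{s,Q}.
\end{equation}

Take finitely many pairwise disjoint finite intervals $W\subset\Z$, called \emph{blocks}. Put $b_W=\max W$ and choose vectors $v_W\in\R^n$ with $|v_W|\leq2^{b_W}$. Let $h_k=v_W$ if $k\in W$, and $h_k=0$ if $k$ lies in no block. A \emph{shifted kernel} is a finite sum
\[
H=\sum_k(D_k\psi_k)(\cdot-h_k),
\]
where each $\psi_k$ has spectrum in $\{100\leq|\xi|_\infty\leq400\}$ and $|\psi_k(x)|\leq(1+|x|^2)^{-4m}$. With $H$ we associate the permutation of the dyadic cubes
\[
\sigma I=I+2^k\lfloor2^{-k}h_k\rfloor,\qquad \ell(I)=2^k,
\]
where the integer part is taken in each coordinate. If $k\leq l$, then $h_k=h_l$ or $|h_k|\leq2^l$, because the blocks are disjoint. This gives the property on which the paper rests: for $\tau\in\{\sigma,\sigma^{-1},\mathrm{id}\}$ and dyadic cubes $I,J$,
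\begin{equation}\label{E:key}
I\subset J\quad\Longrightarrow\quad\tau I\subset3J\ \text{ or }\ \tau I\subset3(\tau J).
\end{equation}
We set $\av f^\tau_{s,I}=\av f_{s,I}+\av f_{s,\tau I}$. All suprema over $I\ni x$ are taken over dyadic cubes.

\begin{prop}\label{pr:shift}
Let $H$ be a shifted kernel and let $f_3,g$ be bounded and compactly supported.
\begin{enumerate}
\item[(a)] If $1<s_1,s_2,s_3<\infty$ and $\sum_j\max(\frac1{s_j},\frac12)<2$, then
\[
\Big|\int B_H(f_1,f_2)f_3\Big|\lesssim\int\sup_{I\ni x}\,\av{f_1}^{\sigma^{-1}}_{s_1,I}\av{f_2}^{\sigma}_{s_2,I}\av{f_3}_{s_3,I}\,dx.
\]
\item[(b)] If $1<s<\infty$, then
\[
\int|g|\,C_Hf\lesssim\int\sup_{I\ni x}\,\av f^{\sigma^{-1}}_{s,I}\av g_{1,I}\,dx.
\]
\end{enumerate}
The constants do not depend on the blocks or on the vectors $v_W$.
\end{prop}

Taking this for granted, we derive the theorems from three claims. We call a random shifted kernel \emph{$q$-regular} if its blocks and its set of scales are fixed, and each $v_W$ has a density $\rho_W$ with $\|\rho_W\|_q\lesssim2^{-nb_W/q'}$.

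\begin{claim}\label{c:dec}
Let $1\leq q\leq2$ and $[K]_q=1$. Then $\widehat K$ is the bounded almost everywhere limit of the Fourier transforms of finite sums $\sum_ic_i\,\E H_i$, where $\sum_i|c_i|\lesssim1$ and the $H_i$ are $q$-regular random shifted kernels.
\end{claim}

\begin{proof}
\emph{Moduli of continuity.} Let $\gamma$ be smooth, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. Put $K_{\leq k}=K\gamma(2^{-k}\cdot)$, $K_k=K_{\leq k}-K_{\leq k-1}$ and $\|u\|_{(k)}=2^{kn/q'}\|u\|_q$. Let $\vartheta$ be smooth, supported in $\{|x|\leq\frac14\}$, with integral $1$. Then $|K*D_k\vartheta|\lesssim2^{-kn}$ because $\widehat K$ is bounded. On the support of $K_k$, the function $K-K*D_k\vartheta$ is an average of differences that occur in $[K]_q$. Hence $\|K_k\|_{(k)}\lesssim1$.

Set $d_k(y)=\|K_k(\cdot-y)-K_k\|_{(k)}$ and $\omega_k(j)=\sup_{|y|\leq2^j}d_k(y)$. The last bound, the product rule and $[K]_q=1$ give $\sum_{k\geq j}d_k(z)\lesssim1$ for $|z|\leq2^{j+1}$. Averaging $d_k(y)\leq d_k(z)+d_k(y-z)$ over $|z|\leq2^j$ shows that $\omega_k(j)$ is at most a constant times the mean of $d_k$ over $\{|z|\leq2^{j+1}\}$ (compare \cite{S21}). Therefore
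\begin{equation}\label{E:moduli}
\sum_{k\geq j}\omega_k(j)\lesssim1,\qquad j\in\Z.
\end{equation}
The subadditivity of $d_k$ and the support of $K_k$ also give
\begin{equation}\label{E:doubling}
\omega_k(j+1)\leq2\omega_k(j),\qquad d_k(y)\leq(1+2^{-j}|y|)\omega_k(j),\qquad\|K_k\|_{(k)}\leq\omega_k(k+3).
\end{equation}

\emph{Splitting the kernel.} Let $\widehat\phi$ be smooth, equal to $1$ for $|\xi|_\infty\leq200$ and to $0$ for $|\xi|_\infty\geq400$, and let $\psi=\phi-D_1\phi$. As $L\to\infty$, the Fourier transform of
\begin{equation}\label{E:trunc}
K_{\leq L}*\sum_{|j|\leq L}D_j\psi=\sum_{|j|\leq L}K_{\leq j-1}*D_j\psi+\sum_{|k|\leq L}K_k*\sum_{j=-L}^kD_j\psi
\end{equation}
tends to $\widehat K$ boundedly and almost everywhere. Each derivative of $\widehat{K_{\leq j-1}}(2^{-j}\cdot)$ is bounded uniformly in $j$. So the first sum on the right is a bounded multiple of a shifted kernel with no blocks.

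Fix $|k|\leq L$ with $K_k\neq0$, so that $\omega_k>0$. Divide $[-L-1,k]\cap\Z$ into the maximal intervals on which $\lfloor\log_2\omega_k\rfloor$ is constant, and let $a_1>\dots>a_r=-L-1$ be their left endpoints. Define
\[
u_1=K_k*D_{a_1}\phi,\qquad u_\nu=K_k*(D_{a_\nu}\phi-D_{a_{\nu-1}}\phi)\quad(2\leq\nu\leq r).
\]
Comparing spectra, we find
\begin{equation}\label{E:split}
K_k*\sum_{j=-L}^kD_j\psi=\sum_{\nu=1}^ru_\nu*\sum_{j=\max(-L,a_\nu-1)}^kD_j\psi.
\end{equation}
Let $X_{k+3}=\{|x|\leq2^{k+3}\}$ and $X_b=\{2^{b-1}<|x|\leq2^b\}$ for $b>k+3$. For $a\leq k$,
\[
K_k*D_a\phi-K_k=\int\big(K_k(\cdot-y)-K_k\big)D_a\phi(y)\,dy,
\]
and on $X_b$ with $b>k+3$ only $|y|\geq2^{b-2}$ contributes. By \eqref{E:doubling} and the decay of $\phi$, the restriction of this function to any $X_b$ has $\|\cdot\|_{(b)}$ norm $\lesssim2^{k-b}\omega_k(a)$. Also, \eqref{E:doubling} gives $\omega_k(a_{\nu-1})\leq4\omega_k(a_\nu)$ and $\|K_k\|_{(k)}\leq16\omega_k(a_1)$. For $\alpha=(k,\nu,b)$ we set
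\[
u_\alpha=u_\nu\one_{X_b},\qquad w_\alpha=2^{k-b}\omega_k(a_\nu),\qquad W_\alpha=[a_\nu-1,b]\cap\Z,
\]
and conclude that $\|u_\alpha\|_{(b)}\lesssim w_\alpha$. For fixed $k$ the numbers $\omega_k(a_\nu)$ lie in distinct dyadic ranges. Thus \eqref{E:moduli} yields, for every $l\in\Z$,
\begin{equation}\label{E:overlap}
\sum_{\alpha:\,l\in W_\alpha}w_\alpha\lesssim\sum_{k>l}\omega_k(l+1)+\sum_{k\leq l}2^{k-l}\lesssim1.
\end{equation}
We keep only finitely many $\alpha$, changing \eqref{E:trunc} by at most $1/L$ in $L^1$.

\emph{Making the blocks disjoint.} Let $C_0$ be the bound in \eqref{E:overlap}. There are measurable sets $Z_\alpha\subset[0,C_0]$ with $|Z_\alpha|=w_\alpha$ such that $Z_\alpha\cap Z_{\alpha'}=\emptyset$ whenever $\alpha\neq\alpha'$ and $W_\alpha$ meets $W_{\alpha'}$. Indeed, choose them in increasing order of $\min W_\alpha$, as in the greedy coloring of an interval graph. Every earlier interval that meets $W_\alpha$ contains $\min W_\alpha$, so \eqref{E:overlap} leaves room for $Z_\alpha$.

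Let $\rho_\alpha$ be the probability density proportional to $|u_\alpha|/w_\alpha+2^{-bn}\one_{\{|x|\leq2^b\}}$. Then $\|\rho_\alpha\|_{(b)}\lesssim1$ and $u_\alpha=w_\alpha\rho_\alpha\beta_\alpha$ with $\|\beta_\alpha\|_\infty\lesssim1$. Let $v_\alpha$ be independent vectors with densities $\rho_\alpha$. The retained part of the second sum in \eqref{E:trunc} equals
\[
\int_0^{C_0}\E\sum_{\alpha:\,z\in Z_\alpha}\sum_j\beta_\alpha(v_\alpha)\,(D_j\psi)(\cdot-v_\alpha)\,dz,
\]
where $j$ runs over the subset of $W_\alpha$ given by \eqref{E:split}. For each $z$ the intervals $W_\alpha$ that appear are disjoint, so the double sum is a bounded multiple of a $q$-regular random shifted kernel. Only finitely many such kernels occur as $z$ varies.
\end{proof}

\begin{claim}\label{c:max}
Consider at most three quantities $A_j(I)=\av{f_j}^{\tau_j}_{s_j,I}$, where $f_j$ is bounded, $1\leq s_j<\infty$ and $\tau_j\in\{\sigma,\sigma^{-1},\mathrm{id}\}$.
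\begin{enumerate}
\item[(a)] If $s_j<p\leq\infty$, then $\|\sup_{I\ni x}A_j(I)\|_p\lesssim\|f_j\|_p$.
\item[(b)] Every dyadic cube $Q_0$ has a family $\mathcal S\ni Q_0$ of dyadic subcubes such that $A_j(I)\lesssim A_j(Q)$ whenever $Q$ is the smallest member of $\mathcal S$ containing $I$, and
\[
\sum_{Q\in\mathcal S}|Q|\prod_jA_j(Q)\leq2\int_{Q_0}\sup_{I\ni x}\prod_jA_j(I)\,dx.
\]
\end{enumerate}
\end{claim}

\begin{proof}
Given finitely many dyadic cubes $I$, apply \eqref{E:key} for $\tau^{-1}$ to the maximal cubes among the $\tau I$. This gives $|\bigcup I|\leq2\cdot3^n|\bigcup\tau I|$. Hence $|\{\sup_{I\ni x}A_j(I)>\lambda\}|\lesssim|\{M_{s_j}f_j>c\lambda\}|$, which proves (a).

The same inequality, together with \eqref{E:local}, \eqref{E:key} and the weak type of $M$, shows that for large $C$ the cubes $I\subset Q$ with $A_j(I)>CA_j(Q)$ for some $j$ cover at most half of $Q$. Starting from $Q_0$, add the maximal such cubes to $\mathcal S$ and iterate. The uncovered parts of the cubes $Q\in\mathcal S$ are disjoint, and (b) follows.
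\end{proof}

The next claim is needed only for $p<1$. It says that averaging removes the shifts.

\begin{claim}\label{c:avg}
Let $1<s_j<r_j<\infty$ for $j=1,2,3$, and assume that
\begin{equation}\label{E:r}
\frac1{r_1}+\frac1{r_3}\leq1,\qquad\frac1{r_2}+\frac1{r_3}\leq1,\qquad\frac1{r_1}+\frac1{r_2}+\frac1{r_3}+\frac1q\leq2.
\end{equation}
If $\sigma$ is associated with a $q$-regular random shifted kernel, then
\[
\E\int\sup_{I\ni x}\,\av{f_1}^{\sigma^{-1}}_{s_1,I}\av{f_2}^{\sigma}_{s_2,I}\av{f_3}_{s_3,I}\,dx\lesssim\int\sup_{I\ni x}\prod_{j=1}^3\av{f_j}_{r_j,I}\,dx.
\]
\end{claim}

\begin{proof}
Expand the product on the left. The term with no shift, and all cubes whose scale lies in no block, are dominated by the right side. It remains to treat $\prod_j\av{f_j}_{s_j,\sigma^{\epsilon_j}I}$, where $\log_2\ell(I)$ lies in a block $W$ and $\epsilon$ is one of $(-1,1,0)$, $(0,1,0)$, $(-1,0,0)$. Let $I^*$ be the ancestor of $I$ with side $2^{b_W}$. By monotone convergence in each orthant, we may assume that all $I^*$ lie in one dyadic cube $Q_0$.

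Apply Claim~\ref{c:max}(b) to the unshifted averages $\av{f_j}_{r_j,I}$. The resulting family $\mathcal S$ is not random. Fix $Q\in\mathcal S$ and normalize $\av{f_j}_{r_j,Q}=1$. Let $\mathcal R$ consist of the cubes $R$ with side $2^{b_W}$, for some block $W$, whose smallest $\mathcal S$-ancestor is $Q$. We write $v_R,\rho_R$ for $v_W,\rho_W$ and define
\[
U_{j,R}(z)=\max\{\av{f_j}_{s_j,I}:\ z\in I,\ \log_2\ell(I)\in W\},\qquad z\in3R.
\]
If $x\in I$ and $I^*=R$, then $\av{f_j}_{s_j,\sigma^{\epsilon_j}I}\lesssim U_{j,R}(x+\epsilon_jv_R)$. So it suffices to prove
\begin{equation}\label{E:corona}
\E\int_Q\sup_{R\in\mathcal R}\one_R(x)\prod_jU_{j,R}(x+\epsilon_jv_R)\,dx\lesssim|Q|.
\end{equation}

Suppose that $z\in3R\cap3R'$, where $R,R'\in\mathcal R$ and $\ell(R')<\ell(R)$. The blocks are disjoint, so each cube in the definition of $U_{j,R}(z)$ is larger than $R'$. It is therefore equal or adjacent to a cube of the same size lying between $R'$ and $Q$. Hence $U_{j,R}(z)\leq C_1$ for a constant $C_1\geq1$. It follows that, for each $j$, the functions $u_{j,R}=U_{j,R}\one_{3R\cap\{U_{j,R}>C_1\}}$ have boundedly overlapping supports. Put $\delta_R=|R|^{-1}\sum_j\int u_{j,R}^{r_j}$. Using \eqref{E:local} once with $R$ and once with $Q$, and the boundedness of $M_{s_j}$ on $L^{r_j}$, we get
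\[
\delta_R\lesssim1,\qquad\sum_{R\in\mathcal R}\delta_R|R|\lesssim|Q|.
\]
Since $U_{j,R}\leq C_1+u_{j,R}$, estimate \eqref{E:corona} follows once we show that
\begin{equation}\label{E:young}
\iint\prod_{j\in Z}u_{j,R}(x+\epsilon_jv)\,\rho_R(v)\,dx\,dv\lesssim\delta_R|R|,\qquad\emptyset\neq Z\subset\{1,2,3\}.
\end{equation}

Let $\Sigma=\sum_{j\in Z}1/r_j$. If $\Sigma\leq1$, use H\"older's inequality in $x$ with exponents $1\leq t_j\leq r_j$, noting that $u_{j,R}^{t_j}\leq u_{j,R}^{r_j}$.

Now let $\Sigma>1$. Any two of $x-v$, $x$, $x+v$, $v$ are coordinates on $\R^{2n}$. By interpolation, the integral of a product of functions of these variables is bounded by a multiple of the product of their Lebesgue norms, provided that the reciprocal exponents lie in $[0,1]$ and add up to $2$. We combine the factors with $\epsilon_j=0$ by H\"older's inequality and put $\rho_R$ in $L^t$, where $1/t=2-\Sigma\in[1/q,1)$. Both steps are allowed by \eqref{E:r}. As $\|\rho_R\|_t\lesssim|R|^{1-\Sigma}$, the left side of \eqref{E:young} is $\lesssim\delta_R^\Sigma|R|\lesssim\delta_R|R|$.
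\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:1} and \ref{th:2}]
Bounded almost everywhere convergence of $\widehat K$ implies convergence of the integrals in \eqref{E:ops}, uniformly in $x$, for each $N$. By Claim~\ref{c:dec} and Fatou's lemma, norm estimates with $p\geq1$ therefore pass from shifted kernels to all $K$ with $[K]_1=1$.

Theorem~\ref{th:2} now follows from Proposition~\ref{pr:shift}(b) with $s<p$ and Claim~\ref{c:max}(a). For Theorem~\ref{th:1} with $p\geq1$, put $p_3=p'$. All $p_j$ exceed $1$ and at most one is less than $2$. So we can apply Proposition~\ref{pr:shift}(a) with some $s_j<p_j$, and finish by H\"older's inequality and Claim~\ref{c:max}(a).

Assume \eqref{E:range}. Then $p_1,p_2<\infty$, and we may suppose that $q\leq2$ and $[K]_q=1$. Choose $s_j<r_j<p_j$ close to $p_j$ for $j=1,2$, take $s_3=2$, and take $r_3$ large. Proposition~\ref{pr:shift}(a) and Claims~\ref{c:dec} and \ref{c:avg} give
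\begin{equation}\label{E:sparse}
\Big|\int B_K(f_1,f_2)f_3\Big|\lesssim\int\sup_{I\ni x}\prod_j\av{f_j}_{r_j,I}\,dx.
\end{equation}
Normalize $\|f_1\|_{p_1}=\|f_2\|_{p_2}=1$, so that $Y=M_{r_1}f_1\,M_{r_2}f_2$ satisfies $\|Y\|_p\lesssim1$. Let $E$ be a bounded set of positive measure and $\lambda=C|E|^{-1/p}$. For large $C$, the set $E'=E\cap\{Y\leq\lambda\}$ has measure at least $|E|/2$. Let $|f_3|\leq\one_{E'}$. If $d\geq0$ is the least integer such that $2^dI$ meets $E'$, then
\[
\av{f_1}_{r_1,I}\av{f_2}_{r_2,I}\lesssim2^{2dn}\lambda,\qquad\av{f_3}_{r_3,I}\lesssim2^{-d(2m-n)/r_3}\leq2^{-4dn}.
\]
Thus the integrand on the right of \eqref{E:sparse} is $\lesssim\min(\lambda,Y)(M\one_E)^{1/(2r_3)}$. By H\"older's inequality with $t=(4r_3)'$, its integral is $\lesssim\lambda^{1-p/t}|E|^{1/t'}\lesssim|E|^{1-1/p}$. Hence $B_K$ maps $L^{p_1}\times L^{p_2}$ to $L^{p,\infty}$. This holds on an open set of exponents, so multilinear Marcinkiewicz interpolation \cite[Section 7.2]{G14} gives the strong type.
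\end{proof}

\section{Proof of Proposition~\ref{pr:shift}}\label{S:proof}

We use the tree method of Lacey and Thiele \cite{LT97,LT00}, localized as in \cite{CDO18}. The shift enters only in Claims~\ref{c:shifted} and \ref{c:tree}. We need the discrete John--Nirenberg and Littlewood--Paley inequalities in the following form; see \cite[Sections 3 and 5]{FJ90}.

\begin{propA}
Let $1<s<\infty$, and let $I,J$ run over the dyadic cubes. For finitely many numbers $\alpha_I\geq0$,
\[
\sup_J\Big(\frac1{|J|}\sum_{I\subset J}\alpha_I^2|I|\Big)^{1/2}\lesssim\sup_J|J|^{-1/s}\Big\|\Big(\sum_{I\subset J}\alpha_I^2\one_I\Big)^{1/2}\Big\|_s.
\]
If $|w_I|\leq\chi_I$ and $w_I$ has spectrum in $\{1\leq\ell(I)|\xi|_\infty\leq2^{15}\}$, then
\[
\Big\|\Big(\sum_I|I|^{-2}|\langle f,w_I\rangle|^2\one_I\Big)^{1/2}\Big\|_s\lesssim\|f\|_s.
\]
\end{propA}

A \emph{tile} is a pair $P=(I_P,\xi_P)$, where $I_P$ is a dyadic cube with side $\ell_P$ and $\xi_P\in\ell_P^{-1}\Z^n$. The cube $\xi_P+\ell_P^{-1}[-1000,1000]^n$ is contained in a cube $\Omega_P$ of side $2^{13}/\ell_P$ from one of the $3^n$ dyadic grids of the one-third trick. We choose $\Omega_P$ depending only on $\ell_P$ and $\xi_P$. Splitting every sum into $3^n$ parts, we consider only tiles for which $\Omega_P$ belongs to one fixed grid $\mathcal G$.

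For a dyadic cube $J$ and $\zeta\in\R^n$, the \emph{tree} $T(J,\zeta)$ consists of the tiles with $I_P\subset J$ and $\zeta\in\Omega_P$. It contains $O(1)$ tiles with any given $I_P$. The \emph{measure} of a family of trees is the sum of the numbers $|J|$.

Let $f[I,\xi]$ be the supremum of $|I|^{-1}|\langle f,w\rangle|$ over all $w$ with spectrum in $\xi+\ell(I)^{-1}[-5,5]^n$ and $|w|\leq\chi_I^3$. Fix $\kappa\in\{1,-2\}$, $\theta\in\R^n$ with $|\theta|_\infty\leq500$, and $\tau\in\{\sigma,\sigma^{-1},\mathrm{id}\}$. Put
\begin{equation}\label{E:coef}
\eta_P=\xi_P+\theta/\ell_P,\qquad a(P)=f[\tau I_P,\kappa\eta_P].
\end{equation}
A tile of $T(J,\zeta)$ is \emph{lacunary} if $\ell_P|\eta_P-\zeta|_\infty\geq20$. For a finite set $\PP$ of tiles, let
\[
\size(\PP)=\sup_{J,\zeta}\Big(\frac1{|J|}\sum_{P\in\PP\cap T(J,\zeta)\text{ lacunary}}a(P)^2|I_P|\Big)^{1/2}.
\]
Taking $J=I_P$ and $\zeta=\eta_P-20\e/\ell_P$, with $\e$ any signed coordinate vector, we see that $a(P)\leq\size(\PP)$ for $P\in\PP$.

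The next claim is a weak form of the embedding theorems of Do and Thiele \cite{DT15} and of Di Plinio and Ou \cite{DO18}. We prove it in the present setting for completeness.

\begin{claim}\label{c:embed}
Let $\tau=\mathrm{id}$, $1<s<\infty$ and $\max(s',2)<t<\infty$. Suppose that $\av f_{s,Q}\leq1$, and that $I_P\subset3Q$, $\ell_P\leq\ell(Q)$ and $\av f_{s,I_P}\leq1$ for all $P\in\PP$. Then $\size(\PP)\lesssim1$. Moreover, for $0<\lambda\leq1$ there is a family of trees of measure $\lesssim\lambda^{-t}|Q|$ such that the tiles of $\PP$ outside these trees have size at most $\lambda$.
\end{claim}

\begin{proof}
\emph{Step 1.} We show that, for any $f$ and $1<s<\infty$,
\begin{equation}\label{E:size}
\size(\PP)\lesssim\max_{P\in\PP}\av f_{s,I_P}.
\end{equation}
Choose admissible functions $w_P$ with $\langle f,w_P\rangle\geq a(P)|I_P|/2$. Fix $\zeta$ and apply the first part of Proposition~A to the lacunary tiles with $\zeta\in\Omega_P$. On its right side it is enough to take $J$ among the cubes $I_P$. Since $1/\chi_J$ is a polynomial, division by $\chi_J$ does not enlarge the spectrum, and $|w_P/\chi_J|\lesssim\chi_{I_P}$ for $I_P\subset J$. So the second part of Proposition~A applies to $e^{-2\pi i\kappa\zeta\cdot x}f\chi_J$ and the functions $e^{-2\pi i\kappa\zeta\cdot x}w_P/\chi_J$. This gives \eqref{E:size}.

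\emph{Step 2.} We show that, for any $f$ and $\lambda>0$, the size can be reduced to $\lambda$ by removing trees of measure $\lesssim\lambda^{-2}\|f\chi_Q\|_2^2$.

Splitting $\PP$ into $14$ parts, we may assume that distinct side lengths have ratio at least $2^{14}$. We may also replace lacunarity by the condition $\ell_P\,\e\cdot(\eta_P-\zeta)\geq20$ for one fixed signed coordinate vector $\e$. By iteration and summation of a geometric series, we may assume that the size so defined is at most $2\lambda$. In particular, $a(P)\leq2\lambda$.

Among the trees whose remaining lacunary tiles satisfy $\sum a(P)^2|I_P|>\lambda^2|J|$, select one for which $\e\cdot\zeta$ is within $1/\max_P\ell_P$ of the supremum. Call these lacunary tiles \emph{marked}, remove the whole tree, and repeat as long as possible. Let $\Theta$ be the measure of the selected trees. Suppose that $P,P'$ are marked in $T(J,\zeta)$ and $T(J',\zeta')$, respectively. Then
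\begin{equation}\label{E:disjoint}
\ell_{P'}<\ell_P,\quad|\eta_P-\eta_{P'}|_\infty\leq10/\ell_{P'}\quad\Longrightarrow\quad I_{P'}\cap J=\emptyset.
\end{equation}
Indeed, $\zeta,\eta_P\in\Omega_P$ gives $|\zeta-\eta_{P'}|_\infty\leq11/\ell_{P'}$. Hence $\zeta\in\Omega_{P'}$ and $\e\cdot(\zeta-\zeta')\geq9/\ell_{P'}$. So $T(J,\zeta)$ was selected first, and $I_{P'}\not\subset J$ because $P'$ was not removed with it.

Let $\tilde w_P=w_P/\chi_Q$ and $F=\sum a(P)\tilde w_P$, summed over the marked tiles. Then $|\tilde w_P|\lesssim\chi_{I_P}$ and $\lambda^2\Theta\leq2\|f\chi_Q\|_2\|F\|_2$. In $\|F\|_2^2$, the pairs with equal side lengths contribute $\lesssim\sum a(P)^2|I_P|\lesssim\lambda^2\Theta$, by Schur's test. Now fix $P$ marked in $T(J,\zeta)$, and consider the marked $P'$ with $\ell_{P'}<\ell_P$ and $\langle\tilde w_P,\tilde w_{P'}\rangle\neq0$. They satisfy $|\eta_P-\eta_{P'}|_\infty\leq6/\ell_{P'}$. By \eqref{E:disjoint}, their cubes avoid $J$, and any two of these cubes with different sides are disjoint. Each cube occurs $O(1)$ times. Therefore
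\[
\sum_{P'}|\langle\tilde w_P,\tilde w_{P'}\rangle|\lesssim\sum_{P'}\int_{I_{P'}}\chi_{I_P}\lesssim\int_{\R^n\setminus J}\chi_{I_P}.
\]
The sum of the right side over $P\in T(J,\zeta)$ is $\lesssim|J|$. Thus $\|F\|_2^2\lesssim\lambda^2\Theta$, and $\Theta\lesssim\lambda^{-2}\|f\chi_Q\|_2^2$.

\emph{Step 3.} For $s\geq2$ the claim follows from Steps 1 and 2. For $s<2$, take $1<s_0<s$ and $A=(C/\lambda)^{s_0/(s-s_0)}$. By \eqref{E:size} with exponent $s_0$, the size for $f\one_{\{|f|>A\}}$ is $\lesssim A^{1-s/s_0}$, hence at most $\lambda/2$ if $C$ is large. Step 2, applied to $f\one_{\{|f|\leq A\}}$ and $\lambda/2$, removes trees of measure $\lesssim\lambda^{-2}A^{2-s}|Q|$. The power of $1/\lambda$ here tends to $s'$ as $s_0\to1$.
\end{proof}

\begin{claim}\label{c:shifted}
Let $\tau\in\{\sigma,\sigma^{-1},\mathrm{id}\}$. The conclusions of Claim~\ref{c:embed} hold if $\av f^\tau_{s,Q}\leq1$, and $I_P\subset Q$ and $\av f^\tau_{s,I_P}\leq1$ for all $P\in\PP$.
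\end{claim}

\begin{proof}
Put $\tau P=(\tau I_P,\xi_P)$. By \eqref{E:key}, each of $\tau$ and $\tau^{-1}$ maps $T(J,\zeta)$ into $2\cdot3^n$ trees $T(J',\zeta)$ with $|J'|=|J|$, and it preserves lacunarity. So the size of any $\PP'\subset\PP$ is at most a constant times the unshifted size of $\tau\PP'$. By \eqref{E:key} again, $\tau\PP$ splits into two parts that satisfy the hypotheses of Claim~\ref{c:embed} with $Q$ and with $\tau Q$. Apply that claim to both parts, with a small multiple of $\lambda$, and pull the trees back by $\tau^{-1}$.
\end{proof}

In both parts of Proposition~\ref{pr:shift} we will estimate a sum over a finite set $\PP$ of tiles. Let $A_j$ denote the averages on the right side of the desired inequality. Apply Claim~\ref{c:max}(b) in each maximal cube $I_P$, and group the tiles by the smallest $Q\in\mathcal S$ containing $I_P$. By homogeneity, it is then enough to bound the sum by a multiple of $|Q|$ when all $I_P$ lie in $Q$ and
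\begin{equation}\label{E:normal}
A_j(J)\leq1\quad\text{for all $j$, whenever $I_P\subset J\subset Q$ for some $P\in\PP$.}
\end{equation}

Fix a Schwartz function $\varphi$ with spectrum in $[-1,1]^n$ and $\sum_{\mu\in\Z^n}\widehat\varphi(\cdot-\mu)=1$. Define $u^\mu$ by $\widehat{u^\mu}=\widehat u\,\widehat\varphi(\cdot-\mu)$.

\begin{proof}[Proof of Proposition~\ref{pr:shift}(a)]
Let $u_1=f_1(\cdot-h_0)$ and $u_2=f_2(\cdot+h_0)$. The scale $k=0$ contributes
\[
\sum_{\mu,\theta\in\Z^n}\iint u_1^{\mu+\theta}(x-y)\,u_2^{\mu}(x+y)\,f_3(x)\,\psi_0(y)\,dy\,dx.
\]
Only $98\leq|\theta|_\infty\leq402$ occurs. In each term we may replace $f_3$ by a smooth frequency projection to $-2\mu-\theta+[-3,3]^n$. For $x$ in a unit dyadic cube $I$, this projection is $\lesssim f_3[I,-2\mu-\theta]$. Similarly,
\[
|u_1^{\mu+\theta}(x-y)|\lesssim(1+|y|)^{6m}f_1[\sigma^{-1}I,\mu+\theta],\qquad|u_2^{\mu}(x+y)|\lesssim(1+|y|)^{6m}f_2[\sigma I,\mu].
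\]
In this part of the proof we define $f[I,\xi]$ using the larger class $|w|\leq\chi_I^{3/2}$, which replaces $6m$ by $3m$ above. Claims~\ref{c:embed} and \ref{c:shifted} hold for this class with the same proofs: after division by $\chi_J$ or $\chi_Q$ the functions are $\lesssim\chi_{I_P}^{1/2}$, and Proposition~A and Step 2 require only a sufficiently large order of decay. Since $(1+|y|)^{6m}\psi_0(y)$ has bounded $L^1$ norm, rescaling to all $k$ gives
\[
\Big|\int B_H(f_1,f_2)f_3\Big|\lesssim\sum_\theta\sum_P|I_P|\,a_1(P)a_2(P)a_3(P).
\]
Here $a_j$ is given by \eqref{E:coef} for $f_j$, with $(\kappa,\theta,\tau)$ equal to $(1,\theta,\sigma^{-1})$, $(1,0,\sigma)$ and $(-2,\theta/2,\mathrm{id})$, respectively. Fix $\theta$ and a finite set $\PP$ satisfying \eqref{E:normal}.

The points $\theta,0,\theta/2$ are more than $40$ apart in the maximum norm. So every tile of a tree is lacunary for at least two indices $j$. By the Cauchy--Schwarz inequality, for $\PP'\subset\PP$,
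\[
\sum_{P\in\PP'\cap T(J,\zeta)}|I_P|\,a_1(P)a_2(P)a_3(P)\leq3|J|\prod_j\size_j(\PP').
\]
The hypothesis on the $s_j$ lets us choose $t_j>\max(s_j',2)$ with $\sum_j1/t_j>1$. For each integer $\nu\geq0$, Claim~\ref{c:shifted} gives a family $\mathcal T_\nu$ of trees of measure $\lesssim2^\nu|Q|$, outside which $\size_j\leq2^{-\nu/t_j}$ for all $j$. Let $\PP_\nu$ be the set of tiles of $\PP$ first covered by $\mathcal T_\nu$. Then $\size_j(\PP_\nu)\lesssim2^{-\nu/t_j}$, and tiles that are never covered contribute nothing. The sum over $\PP$ is therefore $\lesssim\sum_\nu2^{\nu(1-\sum_j1/t_j)}|Q|\lesssim|Q|$.
\end{proof}

We turn to part (b), with the original definition of $f[I,\xi]$. We linearize the supremum by a measurable function $N(x)$ and absorb a unimodular factor into $g$. From now on $a(P)=f[\sigma^{-1}I_P,\xi_P]$.

Let $u=f(\cdot-h_0)$. For a tile $P=(I,\mu)$ of side $1$, obtain $F_P$ from $\one_Iu^\mu$ by applying a smooth Fourier multiplier that equals $1$ on $\mu+[-1,1]^n$ and vanishes outside $\mu+[-2,2]^n$. Rescaling, we get
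\[
f(\cdot-h_k)=\sum_{\ell_P=2^k}F_P,\qquad|F_P|\lesssim a(P)\chi_{I_P}^3.
\]
For $\ell_P=2^k$ write $h_P=h_k$ and $G_P(x,\zeta)=\int F_P(x-y)e^{2\pi i\zeta\cdot y}D_k\psi_k(y)\,dy$. Then
\begin{equation}\label{E:G}
|G_P(x,\zeta)|+\ell_P^{-1}|\nabla_\zeta G_P(x,\zeta)|\lesssim a(P)\chi_{I_P}(x)^3.
\end{equation}
The function $G_P(\cdot,\zeta)$ has spectrum in $\{\xi:100\leq\ell_P|\xi-\zeta|_\infty\leq400\}$, and it vanishes unless $98\leq\ell_P|\xi_P-\zeta|_\infty\leq402$. We have to show that
\[
\Lambda(\PP):=\int g(x)\sum_{P\in\PP}e^{2\pi iN(x)\cdot h_P}G_P(x,N(x))\,dx
\]
is $O(|Q|)$ for finite sets $\PP$ satisfying \eqref{E:normal}.

The \emph{mass} of $P\in\PP$ is the supremum of $|J|^{-1}\int_{N^{-1}(\Omega)}|g|\chi_J^2$ over the dyadic cubes $I_P\subset J\subset Q$ and the cubes $\Omega\subset\Omega_P$ in $\mathcal G$ of side $2^{13}/\ell(J)$. By \eqref{E:normal}, it is at most $1$. The next two claims adapt the mass and tree lemmas of \cite{LT00}.

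\begin{claim}\label{c:mass}
The tiles of mass greater than $\lambda$ are covered by a family of trees of measure $\lesssim\lambda^{-1}|Q|$.
\end{claim}

\begin{proof}
We have $\chi_J^2\lesssim\sum_{i\geq0}3^{-4mi}\one_{3^iJ}$. So for each such tile we can choose a pair $(J,\Omega)$ as above and an index $i\geq0$ with
\[
\int_{3^iJ\cap N^{-1}(\Omega)}|g|\gtrsim\lambda3^{(4m-1)i}|J|.
\]
Fix $i$. In order of decreasing $\ell(J)$, select a maximal collection of these pairs for which the sets $3^iJ\times\Omega$ are disjoint. The selected cubes satisfy
\[
\sum|J|\lesssim\lambda^{-1}3^{-(4m-1)i}\int_{3^iQ}|g|\lesssim\lambda^{-1}3^{-(2m-1)i}|Q|.
\]
For every pair $(J',\Omega')$ with index $i$, some selected pair has $\ell(J)\geq\ell(J')$, $\Omega\subset\Omega'$ and $J'\subset3^{i+1}J$. The corresponding tile then lies in one of the $3^{(i+1)n}$ trees $T(J'',\zeta)$ with $J''\subset3^{i+1}J$, $|J''|=|J|$ and $\zeta$ the center of $\Omega$. Now sum over $i$.
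\end{proof}

\begin{claim}\label{c:tree}
Suppose that $T\subset\PP\cap T(J,\zeta)$ has size at most $S$ and that its tiles have mass at most $\delta$. Then $|\Lambda(T)|\lesssim S\delta|J|$.
\end{claim}

\begin{proof}
Assume $T\neq\emptyset$. Partition $\R^n$ into the maximal dyadic cubes $L$ such that $3L$ contains no $I_P$ with $P\in T$ and $\ell_P\leq\ell(L)$. By maximality, for each $L$ there are a dyadic cube $L'$ of side $2\ell(L)$, equal or adjacent to the parent of $L$, and a tile $P'\in T$ with $I_{P'}\subset L'$. Hence the cubes with $\ell(L)\leq\ell(J)$ lie in a fixed dilate $CJ$, and there are $O(1)$ cubes $L$ of each larger size.

\emph{Small tiles.} If $\ell_P\leq\ell(L)$, then $I_P\subset J\setminus3L$. By \eqref{E:G}, the contribution of these tiles on $L$ is
\[
\lesssim S\delta\sum_P|I_P|\sup_L\chi_{I_P}\lesssim S\delta\int_{J\setminus3L}\Big(\frac{\min(\ell(L),\ell(J))}{|y-c_L|}\Big)^{2m}dy.
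\]
The integral is $\lesssim|L|$, and it is also $\lesssim|J|(\ell(J)/\ell(L))^{2m}$. So the sum over $L$ is $\lesssim S\delta|J|$.

\emph{Large tiles.} Suppose that $T$ contains tiles with $\ell_P>\ell(L)$. Then $L\subset CJ$ and $L'\subset Q$. Let $\Omega\in\mathcal G$ be the cube of side $2^{13}/\ell(L')$ containing $\zeta$. For all these tiles, $\Omega_P\subset\Omega\subset\Omega_{P'}$. Thus they contribute on $L$ only where $N(x)\in\Omega$, and the mass of $P'$ gives
\begin{equation}\label{E:density}
\int_{L\cap N^{-1}(\Omega)}|g|\lesssim\delta|L|.
\end{equation}
Put
\[
V_k=e^{2\pi i\zeta\cdot h_k}\sum_{P\in T,\ \ell_P=2^k}G_P(\cdot,\zeta),\qquad V=\sum_kV_k.
\]
Only lacunary tiles contribute to $V_k$, and the spectra of the $V_k$ have bounded overlap. So $\|V_k\|_\infty\lesssim S$ and $\|V\|_2\lesssim S|J|^{1/2}$. With $\phi$ from the proof of Claim~\ref{c:dec}, the sum $\sum_{k\geq l}V_k$ differs from $V*(e^{2\pi i\zeta\cdot x}D_l\phi)$ by $O(S)$. Therefore
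\begin{equation}\label{E:tails}
\Big|\sum_{k\geq l}V_k(x)\Big|\lesssim S+\inf_LMV,\qquad x\in L,\quad2^l>\ell(L).
\end{equation}

Fix $x\in L$ and write $z=N(x)-\zeta$. Only scales with $2^k|z|_\infty\leq2^{13}$ contribute at $x$. On these scales we replace $G_P(x,N(x))$ by $G_P(x,\zeta)$. By \eqref{E:G}, the total error is $\lesssim S\sum_k2^k|z|\lesssim S$. We are left with
\[
\sum_{k:\ 2^k>\ell(L),\ 2^k|z|_\infty\leq2^{13}}e^{2\pi iz\cdot h_k}V_k(x).
\]
The coefficients $e^{2\pi iz\cdot h_k}$ have variation $O(1)$ on this range of $k$. Indeed, they are constant on each block and equal to $1$ off the blocks. A block $W$ contributes $\lesssim\min(1,2^{b_W}|z|)$ to the variation, the integers $b_W$ are distinct, and at most one block meeting the range has $2^{b_W}|z|_\infty>2^{13}$. Summation by parts and \eqref{E:tails} now bound the last sum by a multiple of $S+\inf_LMV$. By \eqref{E:density}, the large tiles contribute $\lesssim\delta\int_{CJ}(S+MV)\lesssim S\delta|J|$ in total.
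\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:shift}(b)]
Fix a finite $t>\max(s',2)$. For $\nu\geq0$, Claims~\ref{c:shifted} and \ref{c:mass} give a family $\mathcal T_\nu$ of trees of measure $\lesssim2^\nu|Q|$, outside which the size is at most $2^{-\nu/t}$ and the mass is at most $2^{-\nu}$. The tiles first covered by $\mathcal T_\nu$ have size $\lesssim2^{-\nu/t}$ and mass $\lesssim2^{-\nu}$. Assign each of them to one tree of $\mathcal T_\nu$ that contains it. Tiles that are never covered have $G_P=0$. Claim~\ref{c:tree} yields $|\Lambda(\PP)|\lesssim\sum_\nu2^{-\nu/t}|Q|\lesssim|Q|$.
\end{proof}

\section{Counterexample}\label{S:counter}

\begin{proof}[Proof of Proposition~\ref{pr:counter}]
Let $y_1,\dots,y_d\in\R^n$ be linearly independent over the rationals, and let
\[
\Gamma=\Big\{2\sum_{i=1}^d\mu_iy_i:\ \mu\in\{0,1\}^d\Big\}.
\]
Let $U$ be a small ball centered at the origin. Take a smooth $f$ with $\one_{\Gamma+2U}\leq f\leq\one_{\Gamma+3U}$, and set
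\[
K^{(d)}=\frac1{d|U|}\sum_{i=1}^d\one_{y_i+U},
\]
so that $\|K^{(d)}\|_1=1$. If $\gamma\in\Gamma$ has $\mu_i=0$, then $\gamma+2y_i\in\Gamma$. Hence $B_{K^{(d)}}(f,f)\geq1/d$ on $\gamma+y_i+U$. The $d2^{d-1}$ centers $\gamma+y_i$ are distinct, since $i$ is the position of the only odd coefficient. For small $U$ these balls are disjoint, and
\[
\frac{\|B_{K^{(d)}}(f,f)\|_p}{\|f\|_{p_1}\|f\|_{p_2}}\geq\frac{d^{-1}(d2^{d-1}|U|)^{1/p}}{(2^d3^n|U|)^{1/p}}\gtrsim d^{\frac1p-1}.
\]
The kernel $K=\sum_{j\geq1}j^{-2}K^{(2^j)}$ is integrable. By positivity, the norm of $B_K$ is $\gtrsim j^{-2}2^{j(1/p-1)}$ for every $j$, and so it is infinite.
\end{proof}

\end{document}
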